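\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\snabla}{{\slash\!\!\!\!\nabla}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\Part}[2]{\smallskip\noindent\textbf{Part #1:} (\emph{#2})}

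\begin{document}

\title{A Liouville Theorem for the Energy-Critical Yang--Mills Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth, finite energy Yang--Mills fields in $1+4$ dimensions with an
arbitrary compact gauge group. We prove that if, as $t\to\pm\infty$, the energy
stays within distance $|t|/(\log|t|)^N$ of some moving point, then the field is a
Lorentz transform of a static solution. Here $N$ is an absolute constant. No
symmetry, smallness, spatial decay, compactness or nondegeneracy is assumed, and
the radius cannot be replaced by $c|t|$ for any $c>0$. As applications we show
that the equation has no breathers and that slow collisions of bubbles are never
elastic. The main tool is a local energy decay estimate for large fields, which we
prove by a multiplier argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

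Let $G$ be a compact Lie group and let $\la\cdot,\cdot\ra$ be an invariant inner
product on its Lie algebra $\mathfrak g$. Let $A$ be a $\mathfrak g$-valued 1-form
on $\mathbb R^{1+4}$, with covariant derivative
$D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$ and curvature
$F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$.
This paper concerns the Yang--Mills equation:
\begin{equation}\label{ym}
	D^\alpha F_{\alpha\beta} \ = \ 0 \ .
\end{equation}
Write $E_j=F_{0j}$ and $B=(F_{jk})_{1\leqslant j<k\leqslant4}$. The energy density
is $e=\frac12(|E|^2+|B|^2)$, and in this dimension the conserved energy
$\int e\,dx$ is scale invariant.

A classical question about \eqref{ym} asks which solutions hold their energy
together instead of sending it to infinity. Such solutions are called lumps, or
classical glueballs. In $1+3$ dimensions there are none
\cite{Coleman}, \cite{Weder}, \cite{GS}. In $1+4$ dimensions there are many: the
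instantons, the non-minimal static solutions \cite{SSU}, and their Lorentz
transforms. The problem is to decide whether there are any others. The same problem
arises in the study of soliton resolution. A localized solution that oscillates
forever would contradict that conjecture, and a group of bubbles that collides
without radiating is a basic obstruction to proving it.

Formally the answer comes from the scaling vector field, which gives
$\frac{d^2}{dt^2}\int|x|^2e\,dx=2\int|E|^2dx$. If the second moment is bounded,
then $E=0$. For a general finite energy solution, however, this moment need not be
finite. Truncating it produces errors which have no sign and no reason to be
integrable in time. Moreover, convexity says nothing against a lump that spreads
like $|t|^{1/2}$ or faster. We will remove both difficulties.

\subsection{The localization assumption}

For $p>0$ and $|t|$ large we set:
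\begin{equation*}
	\ell_p(t) \ = \ |t|\,(\log|t|)^{-p} \ .
\end{equation*}

\begin{defn}
A finite energy solution of \eqref{ym} is a {\bf soliton} if, after a Lorentz
transformation and a gauge transformation, it satisfies $A_0=0$ and
$\partial_tA_j=0$. This includes the flat connection.
\end{defn}

\begin{assum}[Localization of order $N$]\label{loc}
There exists a function $x(t)\in\mathbb R^4$ such that:
\begin{equation*}
	\lim_{t\to\pm\infty}\ \int_{|x-x(t)|>\ell_N(t)}e(t,x)\,dx \ = \ 0 \ .
\end{equation*}
\end{assum}

\begin{rem}
No rate of convergence is required and no condition is placed on $x(t)$. Inside the
ball the field is arbitrary. It may split into any number of bubbles, concentrate at
any rate, or stay far from all static solutions.
\end{rem}

\subsection{Statement of the main results}

\begin{thm}[Main Theorem]\label{main}
There is an absolute constant $N$ with the following property. Let $G$ be any
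compact Lie group and let $A$ be a smooth, finite energy solution of \eqref{ym} on
$\mathbb R^{1+4}$ which satisfies Assumption \ref{loc}. Then $A$ is a soliton.
\end{thm}

Since $\ell_{N+1}=o(\ell_N)$, each of the hypotheses below implies
Assumption \ref{loc}.

\begin{cor}\label{cor}
A smooth, finite energy solution of \eqref{ym} on $\mathbb R^{1+4}$ is a soliton in
each of the following cases:
\begin{enumerate}[I)]
	\item (No breathers) For some function $x(t)$ one has
	$\lim_{K\to\infty}\sup_{t\in\mathbb R}\int_{|x-x(t)|>K}e\,dx=0$.
	\item (Rigidity of compact solutions) The functions
	$\lambda(t)^4e(t,x(t)+\lambda(t)\,\cdot\,)$, $t\in\mathbb R$, form a precompact
	subset of $L^1(\mathbb R^4)$, where $\lambda(t)=O(\ell_{N+1}(t))$ as $|t|\to\infty$.
	\item (No slow elastic collisions) In each of the two limits $t\to\pm\infty$
	there are finitely many $e_j\in L^1(\mathbb R^4)$ and parameters with
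	$\lambda_j+|x_j-x_k|=O(\ell_{N+1})$ such that:
	\begin{equation*}
		\Big\Vert\, e(t)-\sum_j\lambda_j(t)^{-4}
		e_j\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)\Big\Vert_{L^1} \ \to \ 0 \ .
	\end{equation*}
\end{enumerate}
\end{cor}

\begin{rem}[Sharpness]
Let $G=SU(2)\times SU(2)$ and place an instanton in each factor, with velocities $v$
and $-v$. The sum is an exact solution which is not a soliton, and its energy
outside $|x|\leqslant2|v||t|$ tends to zero. Since $v\neq0$ can be arbitrarily
small, the radius in Theorem \ref{main} is optimal up to the logarithm. We do not
know if every radius $o(|t|)$ is allowed. In particular we do not remove the
restriction on $\lambda(t)$ in Corollary \ref{cor}.II, and we treat only smooth,
global solutions. Concerning the use of both time directions, we note that Jendrej
\cite{Jendrej} constructed energy class solutions which are pure two-bubbles in one
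time direction.
\end{rem}

\subsection{Comparison with previous literature}

Deser \cite{Deser} observed that static solutions of finite energy can only occur
in four space dimensions. For the dynamics of \eqref{ym} without symmetry,
Krieger--Tataru \cite{KT} proved global existence at small energy. Oh--Tataru
\cite{OTthr} proved the threshold conjecture, and showed that a solution which does
not scatter bubbles off a soliton along a sequence of times. This produces solitons
as limits of a localized solution, but it does not identify the solution itself. We
know of no earlier classification of localized solutions to \eqref{ym} which
assumes neither symmetry nor spatial decay.

The closest results are for other energy-critical equations. For the focusing wave
equation, Duyckaerts--Kenig--Merle \cite{DKM} conjectured that solutions which are
compact modulo symmetries are solitons, and they proved this under a nondegeneracy
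hypothesis. Chen--Holmer--Shen \cite{CHS} recently removed that hypothesis in three
space dimensions, by an argument which also uses both ends of the time axis. Under
rotational symmetry, Jendrej--Lawrie \cite{JLwm}, \cite{JLnlw} proved for wave maps
and for the wave equation that a pure multi-bubble in both time directions is
static. Their result needs no logarithmic loss. Martel--Merle \cite{MM} constructed
inelastic collisions of two solitons with distinct speeds in five space dimensions.
Our proof uses no information about the set of static solutions. It also uses no
Cauchy theory, Strichartz estimates or channels of energy.

Several of the tools are borrowed. The multiplier $U$ of Lemma \ref{U_lem} gives the
monotonicity formula used by Sterbenz--Tataru \cite{ST} for wave maps and by
Oh--Tataru \cite{OTthr} for \eqref{ym}. Radial multipliers with a lower order
correction go back to Morawetz \cite{Morawetz}, and piecewise defined ones with a
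surface term appear in Perthame--Vega \cite{PV}. The gauge is that of Uhlenbeck
\cite{Uhl}. That Hardy's inequality improves for divergence free fields is known
from Costin--Maz'ya \cite{CM}; we prove the version we need.

\subsection{Organization of the paper}

Section \ref{setup} collects the multiplier identities, two Hardy estimates, and a
Coulomb gauge outside a moving ball. In Section \ref{reduction} we pass to the rest
frame of the solution.

Section \ref{led} contains the local energy decay estimate and the proof of the
main theorem. Inside a narrow timelike cone we use the normalized scaling field
$U$. Its bulk term is nonnegative for fields of any size, but it only controls the
electric field seen by the observers $U$. Outside of the cone we use a Morawetz
multiplier. This needs a correction term involving the potential $A$, which is only
under control away from the lump. We therefore turn the correction off with a
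weight that vanishes like the power $\gamma$ of the distance to the lump.

Two facts make the scheme close. First, in the Coulomb gauge every nonlinear error
outside the cone is quadratic in the angular derivatives, so the Morawetz bulk
absorbs it. Second, the usual Hardy inequality only allows $\gamma<2$, but the
Coulomb condition lets us take $\gamma>2$. The error made at the lump is then
smaller than the second moment of the energy. This gives a differential inequality
which forces the energy to decay polynomially in space. Sending the vertex of the
cone to infinity then gives $E=0$. The weighted elliptic estimate needed for $A_0$
is proved in the appendix.

\subsection{Basic notation}

\begin{itemize}
	\item The metric is $m=\mathrm{diag}(-1,1,1,1,1)$. Greek indices run from $0$ to
	$4$, Latin indices run from $1$ to $4$, and repeated indices are summed.
	\item From now on $A$ and $\nabla$ stand for spatial components only. The bracket
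	$\la\cdot,\cdot\ra$ includes the sum over suppressed spatial indices.
	\item We write $r=|x|$, $\omega=x/r$, $A_r=\omega\cdot A$, $E_r=\omega\cdot E$ and
	$\snabla=\nabla-\omega\partial_r$. Derivatives act on Cartesian components.
	\item Integrals with no measure indicated are taken at fixed time, and
	$\nm{\cdot}$ is the spatial $L^2$ norm.
	\item $\chi$ is smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and
	$\chi=0$ on $[2,\infty)$.
	\item The constant in $\lesssim$ may depend on $G$. Dependence on the parameter
	$\eta$ introduced below is shown by a subscript.
\end{itemize}

\section{Preliminary Setup}\label{setup}

\subsection{Energy formalism}

In terms of $E$, equation \eqref{ym} and the definition of $F_{0j}$ read:
\begin{equation}\label{ham}
	D_0E_j=D_kF_{kj} \ , \qquad \dv E=-[A_j,E_j] \ , \qquad
	\partial_tA+[A_0,A]=E+\nabla A_0 \ .
\end{equation}
The \emph{Energy-Momentum Tensor}
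\begin{equation*}
	T_{\alpha\beta} \ = \ \la F_{\alpha\mu},F_\beta{}^\mu\ra
	-\tfrac14m_{\alpha\beta}\la F_{\mu\nu},F^{\mu\nu}\ra
\end{equation*}
is divergence free, with $T_{00}=e$ and $T_{0j}=\la E_k,F_{jk}\ra$. For a Lipschitz
vector field $X$ with compact spatial support this gives the \emph{Multiplier
Identity}:
\begin{equation}\label{mult}
	-\frac{d}{dt}\int T_{0\alpha}X^\alpha \ = \ \int K^X \ , \qquad
	K^X=T^{\alpha\beta}\partial_\alpha X_\beta \ .
\end{equation}
The dominant energy condition gives \emph{causality}: the energy on a piece of a
spacelike hyperplane is controlled by the energy on any part of a time slice whose
domain of dependence contains it.

\begin{lem}[Output of the scaling field]\label{U_lem}
Let $\tau=\tau_0+t>0$. In the region $r\leqslant\frac12\tau$ define:
\begin{equation*}
	s=(\tau^2-r^2)^{\frac12} \ , \qquad U=s^{-1}(\tau\partial_t+x\cdot\nabla) \ , \qquad
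	\tE_j=E_j+\tau^{-1}x^kF_{kj} \ .
\end{equation*}
Then $|U^\alpha F_{\alpha\mu}|\lesssim|\tE|$ and
$\tau^{-1}|\tE|^2\leqslant K^U\lesssim\tau^{-1}|\tE|^2$.
\end{lem}

\begin{proof}
We have $\partial_\alpha U_\beta=s^{-1}(m_{\alpha\beta}+U_\alpha U_\beta)$, and in
$1+4$ dimensions $T^\alpha{}_\alpha=-\frac14\la F_{\mu\nu},F^{\mu\nu}\ra$. Hence
$K^U=s^{-1}\la U^\alpha F_{\alpha\mu},U^\beta F_\beta{}^\mu\ra$. The covector
$U^\alpha F_{\alpha\mu}$ has components $\frac\tau s(-\frac x\tau\cdot\tE,\tE)$. Its
square is $\frac{\tau^2}{s^2}(|\tE|^2-|\frac x\tau\cdot\tE|^2)\geqslant|\tE|^2$.
\end{proof}

\subsection{Hardy estimates}

For $b\in\mathbb R$, integration by parts in $\mathbb R^4$ gives:
\begin{equation}\label{hardy_id}
	\int_{r_1<r<r_2}\Big|\partial_ru+\frac{bu}r\Big|^2
	=\int_{r_1<r<r_2}\Big(|\partial_ru|^2+b(b-2)\frac{|u|^2}{r^2}\Big)
	+\frac b{r_2}\int_{r=r_2}|u|^2-\frac b{r_1}\int_{r=r_1}|u|^2 \ .
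\end{equation}
The choice $b=1$ yields the usual Hardy estimate:
\begin{equation}\label{hardy}
	\int_{r_1<r<r_2}\frac{|u|^2}{r^2} \ \leqslant \
	\int_{r_1<r<r_2}|\nabla u|^2+\frac1{r_2}\int_{r=r_2}|u|^2 \ .
\end{equation}
A condition on the divergence improves the constant.

\begin{lem}[Improved Hardy estimate]\label{hardy_lem}
There is an absolute $c_0>0$ such that the following holds. Let $u$ be a
$\mathfrak g$-valued Lipschitz vector field on $r\leqslant\sigma$ which vanishes
near the origin. Suppose that $\dv u=\beta u_r/r+h$ for a scalar function
$\beta\geqslant0$. Then:
\begin{equation}\label{hardy_imp}
	(1+c_0)\int_{r<\sigma}\frac{|u|^2}{r^2} \ \leqslant \
	\int_{r<\sigma}\big(|\nabla u|^2+|h|^2\big)+\frac1\sigma\int_{r=\sigma}|u|^2 \ .
\end{equation}
\end{lem}

\begin{proof}
Let $J=\nm{\partial_ru+u/r}^2+\nm{\snabla u}^2+\nm h^2$. By \eqref{hardy_id} with
$b=1$, the right side of \eqref{hardy_imp} equals $\nm{u/r}^2+J$. So we must show
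$\nm{u/r}^2\lesssim J$. The hypothesis can be written as:
\begin{equation*}
	(1+\beta)\frac{u_r}r \ = \ \omega\cdot\Big(\partial_ru+\frac ur\Big)+\snabla_ju_j-h \ .
\end{equation*}
Therefore $\nm{u_r/r}^2\lesssim J$. Let $\bar u(r)$ be the spherical mean of $u$.
Poincar\'e's inequality on spheres gives $\nm{(u-\bar u)/r}^2\lesssim J$. Finally
$\nm{\bar u/r}=2\nm{\omega\cdot\bar u/r}\leqslant2\nm{u_r/r}+2\nm{(u-\bar u)/r}$.
\end{proof}

We now fix the absolute constants $\gamma_*$, $p$ and $N$ so that:
\begin{equation}\label{consts}
	2<\gamma_*\leqslant3 \ , \qquad \tfrac14\gamma_*^2<1+c_0 \ , \qquad
	p=\frac2{\gamma_*-2} \ , \qquad N=4p+3 \ .
\end{equation}

\subsection{The exterior Coulomb gauge}

We use the following form of Uhlenbeck's lemma, which is obtained from \cite{Uhl}
by inversion; see \cite[Section 3]{OTtop}. If a connection outside a ball in
$\mathbb R^4$ has curvature $B$ which is small in $L^2$, then after an $H^2_{loc}$
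gauge transformation it obeys $\nm{A}_{L^4}+\nm{\nabla A}\lesssim\nm B$. We need a
version on annuli which is smooth in time.

\begin{lem}[Coulomb gauge on moving annuli]\label{gauge_lem}
There is $\epsilon_0=\epsilon_0(G)>0$ such that the following holds. Let $z(t)$ and
$0<\lambda(t)\leqslant\Lambda$ be smooth on $[0,t_1]$. Set $\rho=|x-z(t)|$ and
$\Omega_t=\{\lambda(t)\leqslant\rho\leqslant4\Lambda\}$. Suppose that
$\nm{B(t)}_{L^2(\rho>\lambda/2)}\leqslant\epsilon_0$ for all $t$. Then there is a
smooth gauge on $\bigcup_t\{t\}\times\Omega_t$ in which:
\begin{equation}\label{coulomb}
	\dv A=0 \ \text{ in }\Omega_t \ , \qquad (x-z)\cdot A=0 \ \text{ on }\partial\Omega_t \ ,
	\qquad \int_{\rho=4\Lambda}A_0=0 \ ,
\end{equation}
and, uniformly in $\lambda$ and $\Lambda$:
\begin{equation}\label{gauge_bd}
	\nm{\nabla A}_{L^2(\Omega_t)}+\nm{A/\rho}_{L^2(\Omega_t)}+\nm A_{L^4(\Omega_t)}
	\ \lesssim \ \nm B_{L^2(\Omega_t)} \ .
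\end{equation}
The gauge at $t=0$ can be chosen to depend only on $\Omega_0$ and on the spatial
connection at $t=0$.
\end{lem}

\begin{proof}
\Part{1}{The a priori estimate}
Under the first two conditions in \eqref{coulomb}, Gaffney's identity reads:
\begin{equation*}
	\nm{\nabla A}^2 \ = \ \nm{dA}^2+\frac1\lambda\int_{\rho=\lambda}|A|^2
	-\frac1{4\Lambda}\int_{\rho=4\Lambda}|A|^2 \ .
\end{equation*}
By \eqref{hardy_id} with $b=2$, the boundary terms add up to at most
$\frac12\nm{\nabla A}^2$. Thus
$\nm{\nabla A}\leqslant\sqrt2\nm{dA}\lesssim\nm B+\nm A_{L^4}^2$. No nonzero constant
vector is tangent to a sphere. So Poincar\'e's inequality on
$2\Lambda<\rho<4\Lambda$ gives
$\Lambda^{-1}\int_{\rho=4\Lambda}|A|^2\lesssim\nm{\nabla A}^2$. Estimate
\eqref{hardy} and the Sobolev embedding on dyadic annuli now give:
\begin{equation}\label{sob}
	\nm{A/\rho}+\nm A_{L^4} \ \lesssim \ \nm{\nabla A} \ .
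\end{equation}
This proves \eqref{gauge_bd} whenever $\nm A_{L^4}$ lies below a fixed threshold.
The same argument proves \eqref{sob} for functions with mean zero on
$\rho=4\Lambda$.

\Part{2}{Existence}
We use Uhlenbeck's continuity argument. Consider a smooth path of annuli and of
smooth connections with curvature $O(\epsilon_0)$ in $L^2$. Suppose that at one
point of the path there is a smooth gauge satisfying \eqref{gauge_bd} and the first
two conditions in \eqref{coulomb}. The linearization of these conditions is the
Neumann problem for $\psi\mapsto\dv(\nabla\psi+[A,\psi])$. By \eqref{sob} and the
smallness of $\nm A_{L^4}$, this is an isomorphism from functions with mean zero on
the outer sphere onto compatible data. The implicit function theorem therefore
continues the gauge smoothly along the path, and the continuation is locally unique
up to constants in $G$. Part 1 keeps $\nm A_{L^4}$ small. The $W^{1,q}$ and higher
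elliptic estimates for the system $(d,\dv)$ then keep all derivatives bounded, as
in \cite{Uhl}, so the continuation reaches the end of the path.

At $t=0$ the exterior lemma quoted above gives a potential $A'$ with
$\nm{A'}_{L^4}+\nm{\nabla A'}\lesssim\epsilon_0$. We may take $A'$ smooth on
$\Omega_0$, because smooth maps are dense in $H^2(\Omega_0;G)$. Apply the continuity
argument first to the path $\theta A'$, $0\leqslant\theta\leqslant1$, and then to
the path $A(t)$. A gauge transformation which depends only on $t$, and equals the
identity at $t=0$, gives the condition on $A_0$.
\end{proof}

\section{Preliminary Reduction}\label{reduction}

In this section we show that, in a suitable frame, the lump moves slowly. Let
$M=\int e$ and $P_j=-\int T_{0j}$ be the conserved energy and momentum.

\begin{lem}[Reduction to the rest frame]\label{red_lem}
Let $A$ be as in Theorem \ref{main}, with $M>0$. After a Lorentz transformation the
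following holds. For each $\delta>0$ there is a smooth curve $z(t)$ with
$\sup|\dot z|\leqslant\frac12\delta$ and:
\begin{equation}\label{red}
	\lim_{t\to\pm\infty}\Big(|\dot z(t)|+\int_{|x-z(t)|>\frac12\ell_{N-1}(t)}e\Big) \ = \ 0 \ .
\end{equation}
\end{lem}

\begin{proof}
\step{1}{The energy-momentum is timelike}
With $a,b\in\{2,3,4\}$ we have:
\begin{equation*}
	2(e+T_{01}) \ = \ |E_1|^2+\sum_a|E_a+F_{1a}|^2+\sum_{a<b}|F_{ab}|^2 \ .
\end{equation*}
Suppose $|P|\geqslant M$. After a rotation this expression then vanishes
identically. So the connection is flat on each plane $\{t,x^1=const\}$. On these
planes the Gauss law and the Bianchi identity give $D_aE_a=0$ and $D_aE_b=D_bE_a$.
In a trivializing gauge the $E_a$ are therefore harmonic on $\mathbb R^3$, and they
are square integrable on almost every plane. Thus $F=0$, which contradicts $M>0$. We
conclude that $v=P/M$ has $|v|<1$.

\step{2}{The boost}
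We apply the boost with velocity $v$, with new time
$t'=(1-|v|^2)^{-\frac12}(t-v\cdot x)$. By causality the new solution has finite
energy. Apply the divergence theorem between $t=0$ and $t'=0$ with the cutoff
$\chi(r/\sigma)$. Since $|t|\leqslant|v|r$ in this region, the error is
$O(\int_{r>(1-|v|)\sigma}e(0))$, which tends to zero as $\sigma\to\infty$. So
$(M,P)$ transforms as a vector and the new momentum vanishes.

For $|t|$ large the ball in Assumption \ref{loc} holds more than half of the energy.
By causality, for $|t|$ and $|\bar t|$ large:
\begin{equation}\label{causal}
	|x(t)-x(\bar t)| \ \leqslant \ |t-\bar t|+\ell_N(t)+\ell_N(\bar t) \ .
\end{equation}
It follows that the value of $t'$ at $(t,x(t))$ is comparable to $t$, and changes by
$O(\ell_N(t))$ when $t$ changes by one. So each slice $t'=const$ with $|t'|$ large
passes within $O(\ell_N(t))$ of a point $(t,x(t))$ with $t$ comparable to $t'$. For
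$C$ large, the part of the slice at distance more than $C\ell_N(t)$ from this point
lies in the domain of dependence of $\{t\}\times\{|x-x(t)|>\ell_N(t)\}$. Therefore
Assumption \ref{loc} and \eqref{causal} hold in the new frame, with $\ell_N$
replaced by a constant multiple. From now on we work in this frame.

\step{3}{The center moves slowly}
Fix $t$ with $|t|$ large and put $\ell=\ell_{N-1}(t)$ and
$\psi(x)=(x-x(t))\chi(|x-x(t)|/3\ell)$. If $|\bar t-t|\leqslant\ell$, then
$|x(\bar t)-x(t)|\leqslant2\ell$ by \eqref{causal}. Since $P=0$ we get, uniformly in
$\bar t$ as $|t|\to\infty$:
\begin{equation*}
	\Big|\frac d{d\bar t}\int\psi\,e(\bar t)\Big| \ \lesssim \
	\int_{|x-x(t)|>3\ell}e(\bar t) \ = \ o(1) \ , \qquad
	\int\psi\,e(\bar t) \ = \ M\big(x(\bar t)-x(t)\big)+o(\ell) \ .
\end{equation*}
Hence $|x(\bar t)-x(t)|=o(\ell)$, and in particular $x(t)=o(|t|)$. Choose $t_0$ large
and set $t_{k+1}=t_k+\ell_{N-1}(t_k)$. Interpolate $x(t)$ linearly between the times
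$\pm t_k$ and round off the corners. The resulting curve $z$ has the required
properties.
\end{proof}

\section{Local Energy Decay Estimate}\label{led}

In this section we prove the estimate on which Theorem \ref{main} rests. For
parameters $\tau_0>0$ and $0<\eta\ll1$ we set:
\begin{equation*}
	\tau=\tau_0+|t| \ , \qquad R=\eta\tau \ , \qquad
	\tE_j=E_j+\operatorname{sgn}(t)\,\tau^{-1}x^kF_{kj} \ .
\end{equation*}
The quantity we wish to bound is:
\begin{equation*}
	\cD(\tau_0) \ = \ \int_{-\infty}^\infty\Big(\int_{r<R/2}|\tE|^2
	+\int_{R/4<r<R/2}e\Big)\frac{dt}R \ .
\end{equation*}
We also define two truncated second moments. Both are finite and nonincreasing in
$\sigma$:
\begin{equation*}
	q(\sigma)=\int\min\Big(\frac{r^2}{\sigma^2},1\Big)e(0) \ , \qquad
	Q(\sigma)=\sup_{t\in\mathbb R}\int\min\Big(\frac{r^2}{(\sigma+|t|)^2},1\Big)e(t) \ .
\end{equation*}
Finally, let $z(t)$ be a smooth curve and let $\lambda(t)>0$ be a smooth function of
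$\tau$. We write:
\begin{equation*}
	\rho=|x-z(t)| \ , \qquad \nu(t)=|\dot z|+|\dot\lambda|+\frac{|z|+\lambda}\tau \ , \qquad
	\cE(t)=\int_{\rho>\lambda/2}e(t) \ .
\end{equation*}

\begin{thm}\label{led_thm}
There exist $\eta_0,C_0>0$, and for each $0<\eta\leqslant\eta_0$ there exist
$\delta,C_\eta>0$, such that the following holds. Let $A$ be a smooth, finite energy
solution of \eqref{ym} on $\mathbb R^{1+4}$ and let
$1\leqslant\gamma\leqslant\gamma_*$. Suppose that:
\begin{equation}\label{small}
	\nu+(\tau/\lambda)^{\gamma-1}\cE\leqslant\delta \ \text{ for all }t \ , \qquad
	\lim_{t\to\pm\infty}(\nu+\cE)=0 \ .
\end{equation}
Then we have:
\begin{enumerate}[I)]
	\item (Local energy decay)
	\begin{equation}\label{led_est}
		\cD(\tau_0) \ \leqslant \ C_0\,\eta\,q(\eta\tau_0)
		+C_\eta\int_{-\infty}^\infty\Big(\Big(\frac\lambda\tau\Big)^\gamma
		+\nu^2\frac\lambda\tau\Big)\cE\,\frac{dt}\tau \ .
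	\end{equation}
	\item (Moment bounds)
	\begin{equation}\label{moment}
		\sup_{t\in\mathbb R}\int_{r>R/2}e\leqslant C_0\cD(\tau_0) \ , \qquad
		\sup_{|t|\leqslant\tau_0}\int\min\Big(\frac{r^2}{\tau_0^2},1\Big)e
		\leqslant C_\eta\big(q(\eta\tau_0)+\cD(\tau_0)\big) \ .
	\end{equation}
\end{enumerate}
\end{thm}

We first deduce the main theorem from this.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $M>0$ and work in the frame of Lemma \ref{red_lem}. Fix
$\eta\leqslant\eta_0$ with $C_0^2\eta\leqslant\frac18$. In this proof constants may
depend on $\eta$ and $A$, but not on $\tau_0$.

\step{1}{A differential inequality}
Suppose that for all large $\tau_0$ we can choose $\gamma,z,\lambda$ satisfying
\eqref{small}, and that the integral in \eqref{led_est} is at most $\Theta(\tau_0)$,
where $\Theta$ is nonincreasing. We have
$\sigma q'(\sigma)=-2q(\sigma)+2\int_{r>\sigma}e(0)$. Use \eqref{led_est} and the
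first bound in \eqref{moment} with $\sigma=\eta\tau_0$. For $\sigma$ large this
gives:
\begin{equation}\label{ode}
	\sigma q'(\sigma) \ \leqslant \ -\tfrac74q(\sigma)+C\,\Theta(\sigma/\eta) \ .
\end{equation}
Next we use the second bound in \eqref{moment}, with $\tau_0$ replaced by
$\max(\tau_0,|t|)$. Since $q$ and $\Theta$ are nonincreasing:
\begin{equation}\label{QD}
	Q(\tau_0)+\cD(\tau_0) \ \lesssim \ q(\eta\tau_0)+\Theta(\tau_0) \ .
\end{equation}

\step{2}{Logarithmic decay}
Take $\gamma=1$, $\lambda=\ell_{N-1}(\tau)$, and the curve $z$ of
Lemma \ref{red_lem}. Then \eqref{small} holds for $\tau_0$ large. Indeed, for large
$|t|$ this follows from \eqref{red}, and on a bounded time interval $\cE\to0$
uniformly as $\tau_0\to\infty$ by causality. We may take
$\Theta(\tau_0)=C(\log\tau_0)^{2-N}$. Integrating \eqref{ode} and using \eqref{QD}
gives, for $\sigma$ large:
\begin{equation}\label{logdecay}
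	Q(\sigma) \ \lesssim \ (\log\sigma)^{2-N} \ .
\end{equation}

\step{3}{Polynomial decay}
Now take $\gamma=\gamma_*$, $\lambda=\ell_p(\tau)$ and $z=0$. Then
$\nu\lesssim\lambda/\tau=(\log\tau)^{-p}$, and Chebyshev's inequality gives
$\cE(t)\lesssim(\log\tau)^{2p}Q(\tau)$. By \eqref{consts} and \eqref{logdecay}:
\begin{equation*}
	(\tau/\lambda)^{\gamma-1}\cE \ \lesssim \ (\log\tau)^{4p+2-N} \ = \ (\log\tau)^{-1} \ .
\end{equation*}
So \eqref{small} holds for $\tau_0$ large. The integral in \eqref{led_est} is bounded
by a multiple of:
\begin{equation*}
	\int_{\tau_0}^\infty(\log\tau)^{-p(\gamma_*-2)}Q(\tau)\frac{d\tau}\tau
	\ \leqslant \ \frac{Q(\tau_0)}{\log\tau_0} \ .
\end{equation*}
We take $\Theta=CQ/\log\tau_0$. This term can be absorbed on the left side of
\eqref{QD}, so $\Theta(\tau_0)\lesssim q(\eta\tau_0)/\log\tau_0$. Then \eqref{ode}
gives $\sigma q'\leqslant-\frac32q$ for $\sigma$ large. Hence
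$q(\sigma)\lesssim\sigma^{-3/2}$, and by \eqref{QD}:
\begin{equation*}
	\cD(\tau_0) \ \lesssim \ \tau_0^{-3/2} \ .
\end{equation*}

\step{4}{Conclusion}
Let $\mathcal K\subset\mathbb R^{1+4}$ be compact. As $\tau_0\to\infty$ we have
$\iint_{\mathcal K}|\tE|^2\,dxdt\lesssim\tau_0\cD(\tau_0)\to0$, while $\tE\to E$
uniformly on $\mathcal K$. Therefore $E\equiv0$. In the gauge $A_0=0$ this says that
$\partial_tA=0$.
\end{proof}

The moment bounds only use the energy formalism, so we prove them next.

\begin{proof}[Proof of estimates \eqref{moment}]
By time reversal we may take $t\geqslant0$. Apply \eqref{mult} to
$(1-\chi(4r/R))\partial_t$. The bulk term is $O(R^{-1}\int_{R/4<r<R/2}e)$, and the
boundary term tends to zero as $t\to\infty$ by \eqref{small}. This gives the first
bound.

For the second bound let $\varphi=(r/R)\chi(4r/R)$ and
$y(t)=\int\varphi^2T_{0\alpha}U^\alpha$. For $\eta_0$ small, $y$ is comparable to
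$\int\varphi^2e$. Since $U\varphi=0$ we have:
\begin{equation*}
	K^{\varphi^2U} \ = \ \varphi^2K^U
	+\la U^\alpha F_{\alpha\mu},\partial^\beta(\varphi^2)F_\beta{}^\mu\ra \ .
\end{equation*}
By Lemma \ref{U_lem} this is $O(R^{-1}\varphi\,e^{\frac12}|\tE|)$. Thus
$|y'|\lesssim R^{-1}y^{\frac12}\nm{\tE}_{L^2(r<R/2)}$. By Cauchy--Schwarz,
$y(t)\lesssim q(\eta\tau_0)+\eta^{-1}\cD(\tau_0)$ for $t\leqslant\tau_0$. This
controls the region $r<R/4$. In the region $R/4<r<R/2$ we argue as follows. By the
first bound, $\int_{r>R/2}e\lesssim\cD(\tau_0)$, and its proof also bounds
$\int(1-\chi(4r/R))e$. Since
$\varphi^2+1-\chi(4r/R)\gtrsim\min(r^2/R^2,1)$, the second bound follows.
\end{proof}

It remains to prove \eqref{led_est}. Until the last subsection we work on a time
interval $[0,t_1]$. We choose $\Lambda\geqslant10R(t_1)$ and use the gauge of
Lemma \ref{gauge_lem}. Four constants will be fixed, in this order: $\epsilon$ small,
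$L\geqslant8$ large, $\eta_0$ small, and $\delta$ small depending on $\eta$. The
first two are absolute. By \eqref{small} we may assume $|z|\leqslant R/8$ and
$4\lambda\leqslant R/L$.

\subsection{The multipliers}

Let $g(t,r)$ satisfy $\partial_rg=\chi(r/\Lambda)\Phi(r/R)$, where:
\begin{equation*}
	\Phi(y)=y \ \ (y\leqslant1) \ , \qquad
	\Phi(y)=\frac y4+\frac3{2y}-\frac3{4y^3} \ \ (1\leqslant y\leqslant\sqrt3) \ , \qquad
	\Phi(y)=\frac2{\sqrt3} \ \ (y\geqslant\sqrt3) \ .
\end{equation*}
Then $g\in C^{2,1}$. Write $g''=\partial_r^2g$. For $r<\Lambda$ we have, in the three
regions respectively:
\begin{equation*}
	g''=\frac1R \ , \quad \frac1{4R}\Big(1-\frac{3R^2}{r^2}\Big)^2 \ , \quad 0 \ ; \qquad\qquad
	\Delta g=\frac4R \ , \quad \frac1R+\frac{3R}{r^2} \ , \quad \frac{2\sqrt3}r \ .
\end{equation*}
The function $\Delta g$ is continuous, and it is $C^1$ across $r=\sqrt3R$. So for
$r<\Lambda$:
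\begin{equation}\label{bilap}
	-\frac14\Delta^2g \ = \ \frac3{2R^2}\,dS_{\{r=R\}}
	+\frac{\sqrt3}{2r^3}\,\mathbf 1_{r>\sqrt3R} \ ,
\end{equation}
where $dS$ is surface measure. Our vector field multiplier is:
\begin{equation*}
	X \ = \ \nabla g\cdot\nabla+\chi(2r/R)\,Y \ , \qquad
	Y \ = \ \eta^{-1}(U-\partial_t)-R^{-1}x\cdot\nabla \ .
\end{equation*}
Thus $X=\eta^{-1}(U-\partial_t)$ for $r\leqslant R/2$. For $r\leqslant R$ we have
$|Y|\lesssim\eta(r/R)^2$ and $|\partial_{t,x}Y|\lesssim\eta/R$.

The correction term uses the symmetric matrices:
\begin{equation*}
	W_0=\tfrac12(\Delta g)\,\mathrm{Id}-\nabla^2g \ , \qquad
	W=\zeta\,\big(W_0-\epsilon g''\,\mathrm{Id}-\epsilon n\,\omega\otimes\omega\big) \ ,
\end{equation*}
where:
\begin{equation*}
	n=r^{-1}\big(1-\chi(2r/R)\big)\chi(r/\Lambda) \ , \qquad
	\zeta=\big(1-\chi(\rho/\lambda)\big)^2\min(L\rho/R,1)^\gamma \ .
\end{equation*}
The matrix $W$ is Lipschitz and is supported in $\Omega_t$. We have $\zeta=1$ for
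$r\geqslant R/4$, and $W=(1-\epsilon)R^{-1}\zeta\,\mathrm{Id}$ for $r\leqslant R/2$.
Set $\kappa=(\rho/R)^\gamma$. Direct computation gives:
\begin{align}
	&|W|+\rho|\nabla W|\lesssim\frac\kappa R \ , \qquad
	|\partial_tW|\lesssim(\eta+\nu)\frac\kappa{R\rho} \ , &&r\leqslant R \ , \label{W_in}\\
	&|W|+r|\nabla W|\lesssim\frac1r \ , \qquad
	\eta|\nabla g''|+|\partial_tW|\lesssim\eta\frac{(g'')^{\frac12}}{R^{3/2}} \ , \qquad
	|\partial_t\nabla g|\lesssim\eta g'' \ , &&\frac R2\leqslant r\leqslant\Lambda \ . \label{W_out}
\end{align}
We define:
\begin{equation*}
	\cP(t) \ = \ -\int T_{0\alpha}X^\alpha-\int\la E,WA\ra \ .
\end{equation*}
Its derivative will control the two quantities $\cS=R^{-1}\int_{r<R/2}|\tE|^2$ and:
\begin{equation*}
	\cN=\int_{\Omega_t\cap\{r<R\}}\frac\kappa R\Big(|E|^2+|\nabla A|^2+\frac{|A|^2}{\rho^2}\Big)
	+\int_{R<r<\Lambda}\Big(g''\big(|E|^2+|\nabla A|^2\big)
	+\frac{|E_r|^2+|\snabla A|^2}r+\frac{|A|^2}{r^3}\Big) \ ,
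\end{equation*}
up to the remainder:
\begin{equation*}
	\cR \ = \ \Big(\Big(\frac\lambda\tau\Big)^\gamma+\nu^2\frac\lambda\tau\Big)\frac\cE\tau
	+\frac1\Lambda \ .
\end{equation*}

\begin{rem}\label{far}
For $r>\Lambda$ the multipliers do not depend on time, and $\partial X$, $W$,
$r\nabla W$ and $r^2\Delta^2g$ are all $O(\Lambda^{-1})$. By \eqref{gauge_bd} and
\eqref{A0_crude} below, this region contributes $O(\Lambda^{-1})$ to each integral in
the proof. We will not display these terms when they can be placed in $\cR$.
\end{rem}

\subsection{Some preliminary estimates}

We cover $\Omega_t\cap\{r<\Lambda\}$, with bounded overlap, by annuli of two kinds.
The \emph{inner annuli} are of the form $\sigma<\rho<2\sigma$ with
$\lambda\leqslant\sigma\leqslant R/4$. The \emph{outer annuli} are of the form
$\sigma<r<2\sigma$ with $R/4\leqslant\sigma\leqslant\Lambda/2$. On a given annulus we
write $\nm u_1=\nm{\nabla u}+\sigma^{-1}\nm u$ and:
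\begin{equation*}
	a=\nm A_1 \quad\text{(inner annuli)} \ , \qquad\qquad
	a=\nm{\snabla A}+\sigma^{-1}\nm A \quad\text{(outer annuli)} \ .
\end{equation*}
By the definition of $\cN$:
\begin{equation}\label{a_sum}
	\sum_{inner}\frac{(\sigma/R)^\gamma}Ra^2+\sum_{outer}\frac{a^2}\sigma \ \lesssim \ \cN \ .
\end{equation}

\begin{lem}[Product estimates]\label{prod_lem}
On each annulus we have:
\begin{equation}\label{prod}
	\nm{\,|u|\,|A|\,}\lesssim a\nm u_1 \ , \qquad \nm{\,|A|^2}\lesssim\cE^{\frac12}a \ .
\end{equation}
On the outer annuli we also have $|\omega_j\nabla A_j|\lesssim|\snabla A|$ and
$\nm{\,|A_r|\,|A|\,}\lesssim a^2$.
\end{lem}

\begin{proof}
On inner annuli the first bound follows from $H^1\subseteq L^4$. On outer annuli, the
Sobolev embedding on three-dimensional spheres gives
$\nm A_{L^2_rL^6(S_r)}\lesssim a$, and the trace theorem gives
$\nm u_{L^\infty_rL^3(S_r)}\lesssim\nm u_1$. The first bound then follows from
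H\"older's inequality. For the second, take $u=A$ and use \eqref{gauge_bd}. Finally,
$\dv A=0$ means that $\omega_j\partial_rA_j=-\snabla_jA_j$. This gives the pointwise
bound, and hence $\nm{A_r}_1\lesssim a$. Now take $u=A_r$.
\end{proof}

In particular, since $|B|\lesssim|\nabla A|+|A|^2$:
\begin{equation}\label{e_by_N}
	\int_{\Omega_t\cap\{r<R\}}\frac\kappa R\,e+\int_{R<r<\Lambda}g''e \ \lesssim \ \cN \ .
\end{equation}

For a spatial 2-form $f$ we set
$\Sigma(f)=\partial_j\partial_kg\,\la f_{jl},f_{kl}\ra-\frac12\Delta g\sum_{j<k}|f_{jk}|^2$.
This vanishes for $r\leqslant R$. From the formula for $T_{\alpha\beta}$ we have:
\begin{equation}\label{stress}
	T_{jk}\,\partial_j\partial_kg \ = \ \la E,W_0E\ra+\Sigma(B) \ .
\end{equation}

\begin{lem}[Morawetz identity]\label{mor_lem}
Let $f_{jk}=\partial_jA_k-\partial_kA_j$. Then:
\begin{equation*}
	\int_{r>R/2}\Big(\Sigma(f)+\la\nabla A,\nabla(W_0A)\ra\Big)
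	\ = \ \int_{r>R/2}\Big(\partial_j\partial_kg\,\la\partial_jA,\partial_kA\ra
	-\frac14\Delta^2g\,|A|^2\Big) \ .
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{coulomb} the flux of $A$ through $r=R/2$ vanishes. So we may redefine $A$
in $r<R/2$ to be a smooth, divergence free field on the whole ball. There both
integrands equal $R^{-1}|\nabla A|^2$. It is therefore enough to prove the identity
with both integrals taken over $\mathbb R^4$. We have:
\begin{equation*}
	\partial_lg\,f_{lj}+(W_0A)_j \ = \ \nabla g\cdot\nabla A_j+\tfrac12(\Delta g)A_j
	-\partial_j(\nabla g\cdot A) \ .
\end{equation*}
Pair this with $-\Delta A_j=-\partial_kf_{kj}$ and integrate by parts. Since $df=0$,
the left side gives the first integral. On the right side the gradient drops out,
and the other two terms give the second integral.
\end{proof}

The last estimate we need is proved in the appendix.

\begin{lem}[Weighted estimate for $A_0$]\label{A0_lem}
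Let $w=R^{-1}\min(\rho/R,R/\rho)$. If $\delta$ is small then:
\begin{gather}
	\nm{\nabla A_0}_{L^2(\Omega_t)}+\nm{A_0/\rho}_{L^2(\Omega_t)}
	+\nm{A_0}_{L^4(\Omega_t)} \ \lesssim \ \cE^{\frac12} \ , \label{A0_crude}\\
	\cA^2 \ := \ \int_{\Omega_t}w\Big(|\nabla A_0|^2+\frac{|A_0|^2}{\rho^2}\Big)
	\ \lesssim_\eta \ \delta\,(\cN+\cS)+\cR \ . \label{A0_est}
\end{gather}
\end{lem}

\subsection{Core multiplier estimate}

\begin{prop}[Output of $\cP$]\label{core}
There is $c>0$, independent of $\eta$, such that on $[0,t_1]$:
\begin{equation*}
	\frac{d\cP}{dt} \ \geqslant \ c\,(\cN+\cS)-C_\eta\cR \ .
\end{equation*}
\end{prop}

\begin{proof}
By \eqref{ham}, \eqref{mult} and \eqref{stress} we have $\cP'=I_E+I_B+I_0+I_t$, where:
\begin{align*}
	I_E&=\int_{r<R/2}\big(K^X-\la E,WE\ra\big)+\int_{r>R/2}\la E,(W_0-W)E\ra \ ,
	&I_0&=-\int\la E,W\nabla A_0\ra \ ,\\
	I_B&=\int_{r>R/2}\Sigma(B)+\int\la F_{kj},D_k(WA)_j\ra \ , \\
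	I_t&=\int_{r>R/2}\big(K^X-T_{jk}\partial_j\partial_kg\big)-\int\la E,(\partial_tW)A\ra \ .
\end{align*}

\step{1}{The electric terms}
For $r<R/2$, Lemma \ref{U_lem} gives $K^X\geqslant R^{-1}|\tE|^2$. There we also have
$|\tE|^2\geqslant|E|^2-C\eta e$ and $0\leqslant\zeta\leqslant1$. Therefore:
\begin{equation*}
	|\tE|^2-(1-\epsilon)\zeta|E|^2 \ \geqslant \
	\tfrac\epsilon2|\tE|^2+\tfrac\epsilon2\zeta|E|^2-C\eta\zeta e \ .
\end{equation*}
Using \eqref{e_by_N} and the definition of $W$ we obtain:
\begin{equation}\label{IE}
	I_E \ \geqslant \ \frac\epsilon2\cS+\frac\epsilon{2R}\int_{r<R/2}\zeta|E|^2
	+\epsilon\int_{R/2<r<\Lambda}\big(g''|E|^2+n|E_r|^2\big)-C\eta\cN-C\cR \ .
\end{equation}

\step{2}{The nonlinear magnetic terms}
Let $I_f$ be the expression $I_B$ with the curvature replaced by $f=dA$ and with
$D_k$ replaced by $\partial_k$. We claim that:
\begin{equation}\label{nonlin}
	|I_B-I_f| \ \lesssim \ \cE^{\frac12}\cN+\cR \ .
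\end{equation}
On an inner annulus, \eqref{W_in} bounds the difference of the integrands by
$\frac\kappa R(|A|^2|\nabla A|+|A|^3/\rho+|A|^4)$. By \eqref{prod} its integral is
$O(R^{-1}(\sigma/R)^\gamma\cE^{\frac12}a^2)$.

On an outer annulus we compute in an orthonormal frame which contains $\omega$. In
this frame $\nabla^2g$ and $W$ are diagonal. Each term of the difference is then the
product of the same component of two 2-forms, at least one of which is $[A\wedge A]$
or $[A\wedge WA]$. If this component has a radial index, then the commutator contains
a factor $A_r$. If both indices are tangential, then the corresponding components of
$dA$ and $d(WA)$ contain only tangential derivatives. So by \eqref{W_out} the
difference is bounded by:
\begin{equation*}
	\frac Cr\Big(|A_r|\,|A|\,|\nabla A|+|A|^2\Big(|\snabla A|+\frac{|A|}r\Big)+|A|^4\Big) \ .
\end{equation*}
By Lemma \ref{prod_lem} and \eqref{gauge_bd} its integral is
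$O(\sigma^{-1}\cE^{\frac12}a^2)$. Summing with \eqref{a_sum} proves \eqref{nonlin}.

Since $\dv A=0$ and $W$ vanishes on $\partial\Omega_t$, we have
$\int\la f_{kj},\partial_k(WA)_j\ra=\int\la\nabla A,\nabla(WA)\ra$. Hence
$I_f=I_{out}+I_{in}$, where:
\begin{equation*}
	I_{out}=\int_{r>R/2}\Big(\Sigma(f)+\la\nabla A,\nabla(WA)\ra\Big) \ , \qquad
	I_{in}=\frac{1-\epsilon}R\int_{r<R/2}\la\nabla A,\nabla(\zeta A)\ra \ .
\end{equation*}

\step{3}{The quadratic terms outside the cone}
Let:
\begin{equation*}
	\cN_{out} \ = \ \int_{R/2<r<\Lambda}\Big(g''|\nabla A|^2+\frac{|\snabla A|^2}r
	+\frac{|A|^2}{r^3}\Big) \ .
\end{equation*}
By Lemma \ref{mor_lem} and \eqref{bilap}, the part of $I_{out}$ which does not
contain $\epsilon$ equals, up to $O(\Lambda^{-1})$:
\begin{equation*}
	\int_{R/2<r<\Lambda}\Big(g''|\partial_rA|^2+\frac{\partial_rg}r|\snabla A|^2\Big)
	+\frac3{2R^2}\int_{r=R}|A|^2+\frac{\sqrt3}2\int_{\sqrt3R<r<\Lambda}\frac{|A|^2}{r^3} \ .
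\end{equation*}
This is $\gtrsim\cN_{out}$. Indeed $\partial_rg\geqslant\frac12$ here, and the
integral of $|A|^2$ over $R/2<r<\sqrt3R$ is recovered from the surface term. For the
latter, note that $g''$ vanishes to exactly second order at $\sqrt3R$, and use the
elementary bound $\int_0^1|u|^2dy\leqslant2|u(0)|^2+4\int_0^1(1-y)^2|u'|^2dy$.

The remaining part of $I_{out}$ is
$-\epsilon\int_{r>R/2}\la\nabla A,\nabla(g''A+nA_r\omega)\ra$. By \eqref{W_out} the
term with $g''$ is $O(\epsilon\cN_{out})$. In the term with $n$, the derivatives of
$A$ occur only as $\omega_j\nabla A_j$ or as $\snabla A$. By Lemma \ref{prod_lem} this
term is $O(\epsilon\cN_{out})$ as well. All of these constants are absolute. We now
fix $\epsilon$ so that, for an absolute $c_1>0$:
\begin{equation}\label{Iout}
	I_{out} \ \geqslant \ c_1\cN_{out}-C\cR \ .
\end{equation}

\step{4}{The quadratic terms inside the cone}
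Let $u=\zeta^{\frac12}A$, extended by zero to $\rho<\lambda$. We have the pointwise
identities:
\begin{equation*}
	\la\nabla A,\nabla(\zeta A)\ra=|\nabla u|^2-|\nabla\zeta^{\frac12}|^2|A|^2 \ , \qquad
	\dv u=\frac\gamma2\,\mathbf 1_{\rho<R/L}\frac{(x-z)\cdot u}{\rho^2}+h \ .
\end{equation*}
Here $h$ comes from the derivative of $\chi(\rho/\lambda)$. It is supported in
$\lambda<\rho<2\lambda$, and $\nm h^2\lesssim(L\lambda/R)^\gamma\cE$ by
\eqref{gauge_bd}. In the same way:
\begin{equation*}
	\int|\nabla\zeta^{\frac12}|^2|A|^2 \ \leqslant \
	\frac{\gamma^2}4\int_{\rho<R/L}\frac{|u|^2}{\rho^2}+C(L\lambda/R)^\gamma\cE \ .
\end{equation*}
Apply Lemma \ref{hardy_lem} on the balls $\rho<\sigma$, and average over
$R/L<\sigma<R/4$ with respect to $d\sigma/\sigma$. By \eqref{consts} the number
$\theta=\gamma_*^2/(4+4c_0)$ is less than one, and we get:
\begin{equation*}
	\frac{\gamma^2}4\int_{\rho<R/L}\frac{|u|^2}{\rho^2} \ \leqslant \
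	\theta\int_{r<R/2}|\nabla u|^2+\nm h^2
	+\frac1{\log(L/4)}\int_{r<R/2}\frac{|u|^2}{\rho^2} \ .
\end{equation*}
On the other hand, \eqref{hardy} applied to $\chi(2r/R)u$ gives, with an absolute
constant:
\begin{equation*}
	\frac1R\int_{r<R/2}\frac{|u|^2}{\rho^2} \ \lesssim \
	\frac1R\int_{r<R/2}|\nabla u|^2+\cN_{out} \ .
\end{equation*}
We fix $L$ so large that the term with $1/\log(L/4)$ is absorbed. Together with
\eqref{Iout} this yields, for an absolute $c_2>0$:
\begin{equation*}
	I_f \ \geqslant \ c_2\Big(\frac1R\int_{r<R/2}\Big(|\nabla u|^2+\frac{|u|^2}{\rho^2}\Big)
	+\cN_{out}\Big)-C_\eta\cR \ .
\end{equation*}
For $\rho>2\lambda$ and $r<R$ the weights $\zeta$ and $\kappa$ are comparable, and
$\zeta|\nabla A|^2\lesssim|\nabla u|^2+|u|^2/\rho^2$. The annulus
$\lambda<\rho<2\lambda$ contributes $O_\eta(\cR)$ to $\cN$. Adding \eqref{IE} and
\eqref{nonlin} we therefore find, for an absolute $c_3>0$:
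\begin{equation}\label{IEB}
	I_E+I_B \ \geqslant \ c_3(\cN+\cS)-C(\eta+\delta^{\frac12})\cN-C_\eta\cR \ .
\end{equation}

\step{5}{The term with $A_0$}
Write $W=w_1\mathrm{Id}+w_2\,\omega\otimes\omega$. Then $w_1$ is radial for $r>R/4$
and $w_2$ is supported in $r\geqslant R/2$. We integrate by parts and use the Gauss
law:
\begin{equation*}
	I_0 \ = \ \int\la\nabla w_1\cdot E,A_0\ra-\int w_1\la[A_j,E_j],A_0\ra
	-\int w_2\la E_r,\partial_rA_0\ra \ .
\end{equation*}
For $r<R$ we have $\kappa/R\lesssim w$, because $\gamma\geqslant1$. For $r>R$ we have
$1/r\lesssim w$, and there the first and third terms involve only the component
$E_r$. So these two terms are $O(\cN^{\frac12}\cA+\cR)$. On each annulus
$\int|E|\,|A|\,|A_0|\lesssim\cE^{\frac12}a\nm{A_0}_1$ by \eqref{prod}. By
\eqref{a_sum} the second term obeys the same bound. Lemma \ref{A0_lem} now gives:
\begin{equation}\label{I0}
	|I_0| \ \leqslant \ \tfrac14c_3\,\cN+C_\eta\,\delta\,(\cN+\cS)+C_\eta\cR \ .
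\end{equation}

\step{6}{The remaining terms}
The bounds on $Y$ and $\partial_t\nabla g$ show that
$|K^X-T_{jk}\partial_j\partial_kg|\lesssim\eta g''e$ for $R/2<r<\Lambda$. We use
\eqref{e_by_N} for this term, and \eqref{W_in}, \eqref{W_out} with Cauchy--Schwarz for
the term with $\partial_tW$. This gives $|I_t|\lesssim(\eta+\delta)\cN$. Add this to
\eqref{IEB} and \eqref{I0}. The proposition follows by choosing first $\eta_0$ and
then $\delta$ small.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of estimate \eqref{led_est}]
Since $|X|\lesssim\min(r/R,1)$ and $|W|\lesssim1/\rho$, estimate \eqref{gauge_bd}
gives, uniformly in $\Lambda$:
\begin{equation*}
	|\cP(t)| \ \lesssim \ \int\min(r/R,1)\,e+\cE \ \lesssim \ \eta^{-1}\nu M+\cE \ .
\end{equation*}
This tends to zero as $t\to\infty$ by \eqref{small}.

We integrate Proposition \ref{core} over $[0,t_1]$. We do the same for the time
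reversed solution, with the curve $z(-t)$ and with the same gauge at $t=0$, and we
call its functional $\check\cP$. At $t=0$ time reversal fixes $A$, $B$, $X$ and $W$,
and it changes the sign of $E$. So all terms which are linear in $E$ cancel in the
sum:
\begin{equation*}
	-\cP(0)-\check\cP(0) \ = \ 2\int X^0e(0) \ \lesssim \
	\eta\int_{r<\eta\tau_0}\frac{r^2}{(\eta\tau_0)^2}\,e(0) \ \leqslant \ \eta\,q(\eta\tau_0) \ .
\end{equation*}
We add the two integrated inequalities and use \eqref{e_by_N}. With $\cR$ defined by
the same formula for $t<0$, this gives:
\begin{equation*}
	\int_{-t_1}^{t_1}\Big(\int_{r<R/2}|\tE|^2+\int_{R/4<r<R/2}e\Big)\frac{dt}R
	\ \leqslant \ C\eta\,q(\eta\tau_0)+C_\eta\int_{-t_1}^{t_1}\cR\,dt
	+C\big(|\cP(t_1)|+|\check\cP(t_1)|\big) \ ,
\end{equation*}
where $C$ is independent of $\eta$. The left side is gauge invariant and does not
depend on $\Lambda$. We let $\Lambda\to\infty$ and then $t_1\to\infty$. This proves
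\eqref{led_est} and completes the proof of Theorem \ref{led_thm}.
\end{proof}

\section{Appendix: A Weighted $L^2$-Elliptic Estimate}

\begin{proof}[Proof of Lemma \ref{A0_lem}]
\step{1}{The equation for $A_0$}
By \eqref{coulomb} we have $\int_{\Omega_t}\la A,\nabla\psi\ra=0$ for every smooth
$\mathfrak g$-valued function $\psi$. Choose a spatial vector field $V$ which equals
the velocity of $\partial\Omega_t$ on that boundary. We may take it to be supported
in $\Omega'_t=\Omega_t\setminus\{2\lambda<\rho<2\Lambda\}$, with
$|V|+\rho|\nabla V|\lesssim\nu$. Differentiating in time, with $\psi$ fixed:
\begin{equation*}
	0=\int_{\Omega_t}\Big(\la\partial_tA,\nabla\psi\ra+\dv\big(V\la A,\nabla\psi\ra\big)\Big)
	=\int_{\Omega_t}\la\partial_tA+H,\nabla\psi\ra
	+\int_{\Omega_t}\la A,\nabla(V\cdot\nabla\psi)\ra \ ,
\end{equation*}
where $H=(\dv V)A+V\cdot\nabla A-A\cdot\nabla V$. The last integral vanishes. The
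field $H$ is supported in $\Omega'_t$, and $\nm H\lesssim\nu\cE^{\frac12}$ by
\eqref{gauge_bd}. Using \eqref{ham} we obtain, for all $\psi\in H^1(\Omega_t)$:
\begin{equation}\label{weak}
	\int_{\Omega_t}\la\nabla A_0,\nabla\psi\ra
	\ = \ -\int_{\Omega_t}\la E+[A,A_0]+H,\nabla\psi\ra \ .
\end{equation}
Take $\psi=A_0$. Since \eqref{sob} applies to $A_0$ and $\nm A_{L^4}$ is small, we get
\eqref{A0_crude}.

\step{2}{The left side}
Now take $\psi=wA_0$ and let $u=w^{\frac12}A_0$. Since $|\nabla w|=w/\rho$, the left
side of \eqref{weak} equals $\int(|\nabla u|^2-\frac14|u|^2/\rho^2)$. We apply
\eqref{hardy}, whose boundary term is $O(\Lambda^{-1})$ by \eqref{A0_crude}. This
shows that the left side is at least $c\cA^2-C\Lambda^{-1}$. We also note that:
\begin{equation*}
	\int_{\Omega_t}w^{-1}\Big(|\nabla\psi|^2+\frac{|\psi|^2}{\rho^2}\Big) \ \lesssim \ \cA^2 \ .
\end{equation*}

\step{3}{The right side}
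By the Sobolev embedding on dyadic annuli, the term with $[A,A_0]$ is
$O(\cE^{\frac12}\cA^2)$, and it can be absorbed. For the term with $E$ let
$\varphi=(1-\chi(\rho/\lambda))\chi(\rho/2\Lambda)$. The Gauss law gives:
\begin{equation*}
	\int_{\Omega_t}\la E,\nabla\psi\ra=\int_{\Omega'_t}\Big((1-\varphi)\la E,\nabla\psi\ra
	-\la\nabla\varphi\cdot E,\psi\ra\Big)+\int_{\Omega_t}\varphi\la[A_j,E_j],\psi\ra \ .
\end{equation*}
On each annulus the last term is $O(\cE^{\frac12}a\nm\psi_1)$ by \eqref{prod}. By
Cauchy--Schwarz we conclude that:
\begin{equation*}
	\cA^2 \ \lesssim \ \frac\lambda{R^2}\int_{\lambda<\rho<2\lambda}\big(|E|^2+|H|^2\big)
	+\cE\sum_{inner}\frac\sigma{R^2}a^2+\cE\sum_{outer}\frac{a^2}\sigma+\frac1\Lambda \ .
\end{equation*}
For $\rho<2\lambda$ we have $r/\tau\lesssim\nu$, so $|E|^2\lesssim|\tE|^2+\nu^2e$. The
first term is therefore $O_\eta(\nu\cS+\cR)$. On inner annuli
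$\sigma/R\leqslant(\tau/\lambda)^{\gamma-1}(\sigma/R)^\gamma$. So by \eqref{a_sum} and
\eqref{small} the two sums are $O(\delta\cN)$. This proves \eqref{A0_est}.
\end{proof}

\end{document}
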